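\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\TT{\mathbb T}
\newcommand\G{{\sf G}}
\newcommand\Y{{\sf Y}}
\newcommand\U{{\sf U}}
\newcommand\g{\mathfrak g}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\SL{\operatorname{SL}}
\newcommand\M{\operatorname{M}}
\newcommand\vol{\operatorname{vol}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}
\title[Dimension growth for subvarieties of $\SL_n$]{Dimension growth for integral points on subvarieties of $\SL_n$}
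\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gorodnik and Nevo proved that a proper subvariety of a simple group variety contains only a power-small proportion of the integral points of bounded height. We find the correct power for $\SL_n$, when $n$ is large in terms of the codimension $c$ of the subvariety. For the number of points of norm at most $T$ we obtain
\begin{enumerate}
\item The sharp bound $O(T^{n^2-n-c})$, with a constant depending only on $n$ and the degree,
\item A further power saving for irreducible subvarieties which are not components of linear sections of codimension $c$,
\item The bound $O(T^{n^2-n-c/160})$, valid for all $n\ge3$ and all $c$.
\end{enumerate}
The proof intersects many translates of the subvariety and exploits the curvature of the intersection.
\end{abstract}

\maketitle

\section{Introduction and Statement of results}

Let $n\ge3$. We regard $\G=\SL_n$ as a hypersurface in the space $\M_n$ of matrices, write $\|\cdot\|$ for the operator norm, and set
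$$
\Gamma=\G(\ZZ),\qquad B_T=\{g\in\G(\RR):\,\|g\|\le T\},\qquad \Gamma_T=\Gamma\cap B_T .
$$
With $\alpha=n^2-n$, one has $|\Gamma_T|\asymp\vol(B_T)\asymp T^\alpha$ for $T\ge2$ (see \cite{DRS}).

Subvarieties are closed, defined over $\CC$, and possibly reducible. The codimension of $\Y\subset\G$ is the least codimension in $\G$ of a component, and $\deg(\Y)$ is the sum of the degrees of the components. We put
$$
N_T(\Y)=|\Y\cap\Gamma_T|.
$$

\subsection{Integral points on subvarieties}
How many points of $\Gamma_T$ can lie on a proper subvariety? Extending a method of Nevo and Sarnak \cite{NS}, Gorodnik and Nevo \cite{GN} obtained a power saving on every simply connected simple group over a number field. For $\SL_n$ and irreducible $\Y$ of codimension $c$, their estimate is
\begin{equation}\label{eq:GN}
N_T(\Y)\ll_{n,\deg(\Y),\epsilon}T^{\,n^2-n-\frac{c}{2n_e(n^2+n)}+\epsilon},
\end{equation}
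where $n_e$ is the least even integer $\ge n-1$. Particular subvarieties, such as those defined by the trace or the characteristic polynomial, have since been studied closely (see \cite{HOS,OS,BGS}). For a general subvariety we know of no improvement of \eqref{eq:GN}, and it is still the bound quoted in \cite{AW} for unimodular matrices with a repeated eigenvalue.

The saving in \eqref{eq:GN} is about $c/(2n^3)$. Our main result is that the true saving is $c$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. If $c\ge1$ and $n\ge Cc^7$, then every subvariety $\Y$ of $\SL_n$ of codimension $c$ satisfies
$$
N_T(\Y)\ll_{n,\deg(\Y)}T^{\,n^2-n-c}.
$$
\end{theorem}

Nothing is assumed about the degree, the coefficients or the singularities of $\Y$. The bound is sharp: by the pigeonhole principle, one of the varieties obtained by fixing $c$ entries of the first row contains $\gg T^{\alpha-c}$ points of $\Gamma_T$. Some restriction on $c$ is necessary, since the stabiliser of a basis vector has codimension $n$ and contains $\gg T^{\alpha-n+1}$ points. The constant $C$ is large, and we do not determine the sharp exponent for small $n$ or for other groups.

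\begin{remark}
The proof of \eqref{eq:GN} covers $\Y\cap\Gamma$ by $O(p^{\dim\Y})$ congruence classes modulo a prime $p$. Even if $\Gamma_T$ were evenly distributed modulo $p$ up to the limit $p^{n^2-1}\asymp T^\alpha$, this would give only the saving $cn/(n+1)$, and square-root error terms would give half of that. Theorem \ref{th:main} also goes beyond the dimension growth theorems \cite{HB2,BHS,Sa,Ve}. These give $T^{\dim\Y-1+\epsilon}$ for suitable affine varieties, whereas the bound here is $T^{\dim\Y-(n-1)}$.
\end{remark}

\begin{example}\label{ex:generic}
For $c=1$ we get a Schwartz--Zippel lemma for $\SL_n(\ZZ)$, $n\ge C$. A polynomial which is not identically zero on $\SL_n$ vanishes at a random element of $\Gamma_T$ with probability $O(1/T)$, the constant depending only on $n$ and the degree. For instance, a proportion $1-O(1/T)$ of $\Gamma_T$ has non-zero entries, non-zero minors, distinct eigenvalues and distinct singular values (compare \cite[\S1.2]{GN}).
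\end{example}

\subsection{Subvarieties of maximal growth}
Only linear sections can attain the bound of Theorem \ref{th:main}.

\begin{theorem}\label{th:nonlinear}
Let $n\ge Cc^7$, and let $\Y\subset\SL_n$ be irreducible of codimension $c$. If $\Y$ is not contained in an affine subspace of $\M_n$ of codimension $c$, then
$$
N_T(\Y)\ll_{n,\deg(\Y)}T^{\,n^2-n-c-\delta},\qquad\delta=10^{-6}c^{-2}.
$$
\end{theorem}

\begin{example}
The matrices with a repeated eigenvalue form an irreducible hypersurface in $\SL_n$. It is invariant under conjugation and the trace is not constant on it, so it lies in no hyperplane. Hence for $n\ge C$ it contains $O(T^{n^2-n-1-10^{-6}})$ points of $\Gamma_T$.
\end{example}

\subsection{Subvarieties of arbitrary codimension}
On the way we prove a weaker bound which holds without restriction, and in which the saving does not decay with $n$.

\begin{theorem}\label{th:crude}
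For every $n\ge3$ and every subvariety $\Y\subset\SL_n$ of codimension $c$,
$$
N_T(\Y)\ll_{n,\deg(\Y)}T^{\,n^2-n-c/160}.
$$
\end{theorem}

\subsection{The method and the fundamental estimates}
Nearly every $\gamma\in\Gamma_T$ factors as $\ell ar$ with $\ell,r\in\Gamma$ small. By H\"older's inequality, it is then enough to count the points $a$ on an intersection of $j$ translates $\ell_i^{-1}\Y r_i^{-1}$. In this count we give up the saving $T^{-n}$ which comes from the equation $\det a=1$. The loss is shared among $j\asymp n^2$ translates, and so becomes negligible. If $\Y$ is not linear, the second fundamental forms of the translates are almost always largely independent, and this gains a fixed power of $T$ for each translate. Linear sections leave no room for loss and are treated by Fourier analysis.

The combination of translates with a high moment goes back to Burgess \cite{Bu}. Intersections of translates are used for escaping from subvarieties in \cite{EMO,LP}. The gain from curvature comes from the simplest case of the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB2}.

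We rely on two known analytic estimates. Let $\beta_H$ be the normalised Haar measure on $B_H$. Unitary representations of $\G(\RR)$ without invariant vectors are uniformly $L^{2(n-1)+}$ (see \cite{DRS,Oh}). The spectral transfer principle \cite[Ch.~5]{GN1} therefore bounds the norm of $\beta_H$ in them by $O_\epsilon(\vol(B_H)^{-1/(2n_e)+\epsilon})$, and in particular:

\begin{theorem}\label{th:gap}
If $\pi$ is a unitary representation of $\G(\RR)$ without invariant vectors, then $\|\pi(\beta_H)\|\ll_n H^{-n/4}$ for $H\ge2$.
\end{theorem}

The second estimate is due to Str\"ombergsson, S\"odergren and Vishe. It is proved by the delta method of \cite{HB1}, and the argument can also be found in \cite[\S\S3--4]{SX}. We write $e(z)=e^{2\pi iz}$, $\langle\xi\rangle$ for the distance from $\xi$ to the nearest integral vector, and $d(q)$ for the divisor function.

\begin{theorem}[{\cite[\S5]{SSV}}]\label{th:SSV}
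For $w\in C_c^\infty(\RR^4)$, $Y\ge1$ and $\xi\in\RR^4$,
$$
\sum_{g\in\SL_2(\ZZ)}w(g/Y)\,e(\xi\cdot g)\ll_w Y^2\sum_{q\le Y}\frac{d(q)}{q^{3/2}}\left(1+\frac{Y\langle q\xi\rangle}{q}\right)^{-1}.
$$
\end{theorem}

From now on $T$ is large, and implied constants may depend on $n$, on the degrees of the given polynomials, and on auxiliary exponents. The constructible sets that occur belong to finitely many algebraic families, so their closures have bounded degree. We use the trivial bounds for a variety of dimension $k$ and bounded degree. It has $O(X^k)$ integral points of norm at most $X$, of which $O((X/p)^k)$ lie in a given class modulo a prime $p\ll X$. Its integral points meet $O(p^k)$ classes modulo $p$.

\section{Factorisation of lattice points}

We first show that few elements of $\Gamma_T$ fail to factor efficiently, and then deduce Theorem \ref{th:crude}. Let $\cO=\{g\in\G(\RR):\,\|g\|,\|g^{-1}\|\le2\}$.

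\begin{proposition}\label{p:factor}
Let $0<\tau\le1/10$ and $\eta>0$. All but $O(T^{\alpha-\tau n/8})$ elements of $\Gamma_T$ lie in a union of $O(1)$ products $\Gamma_{H_1}\Gamma_X\Gamma_{H_2}$ with
$$
H_1,H_2\ge T^\tau,\qquad X\ge T^{1-4\tau},\qquad H_1XH_2\ll T^{1+\eta}.
$$
\end{proposition}

\begin{proof}
Fix an integer $k\ge\max(2/\tau,2n/\eta)$ and put $H=16T^{1/k}$. Let $E\subset\Gamma\backslash\G(\RR)$ be the set of points which have no representative $y$ with $\|y\|,\|y^{-1}\|\le T^{\eta/4}$. By reduction theory, a lattice in $E$ has a non-zero vector of length $\ll T^{-\eta/(4n)}$. Siegel's mean value formula gives $\vol(E)\ll T^{-\eta/4}$. If $P$ is the operator defined by $\beta_H$ on $L^2(\Gamma\backslash\G(\RR))$, then Theorem \ref{th:gap} yields
$$
\|P1_E\|\ll\vol(E)^{1/2}+H^{-n/4}\ll T^{-n/(4k)},
$$
where $1_E$ acts by multiplication.

Choose $x\in\cO$ uniformly, choose $g_1,\dots,g_k$ independently with law $\beta_H$, and consider the walk $\Gamma xg_1\cdots g_s$. Each of the intervals $[\tau k,2\tau k]$ and $[k-2\tau k,k-\tau k]$ contains at least $\tau k/2$ integers, and $\Gamma x$ has bounded density. Applying the norm bound once for each of these integers, as in \cite{KM}, we see that the walk stays in $E$ throughout one of the two intervals with probability $\ll T^{-\tau n/8}$.

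For $\gamma\in\Gamma_T$, let $\Omega_\gamma$ be the event $xg_1\cdots g_k\in\gamma\cO$. By the Cartan decomposition, every $h\in B_{4T}$ is a product $h_1\cdots h_k$ with $\|h_i\|\le(4T)^{1/k}$. Then
$$
h=(h_1o_1)(o_1^{-1}h_2o_2)\cdots(o_{k-1}^{-1}h_k)
$$
has all its factors in $B_H$, for any $o_i\in\cO$. So the density of $g_1\cdots g_k$ on $B_{4T}$ is $\gg\vol(B_H)^{-k}\gg T^{-\alpha}$, and $\Omega_\gamma$ has probability $\gg T^{-\alpha}$.

Each outcome belongs to $O(1)$ of the events $\Omega_\gamma$. Hence, for all but $O(T^{\alpha-\tau n/8})$ elements $\gamma$, some outcome in $\Omega_\gamma$ lies outside $E$ at a time $s$ in the first interval and at a time $s'$ in the second. Write $xg_1\cdots g_s=\gamma_1y$ and $xg_1\cdots g_{s'}=\gamma_2y'$, where $\gamma_1,\gamma_2\in\Gamma$ and $y^{\pm1},y'^{\pm1}$ have norm at most $T^{\eta/4}$. The three factors of $\gamma=\gamma_1(\gamma_1^{-1}\gamma_2)(\gamma_2^{-1}\gamma)$ have norms
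$$
\ll T^{s/k+\eta/4},\qquad \ll T^{(s'-s)/k+\eta/2},\qquad \ll T^{(k-s')/k+\eta/4},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crude}]
For $c\ge2n$ the trivial bound $T^{n^2-1-c}$ suffices. Let $c<2n$, and apply Proposition \ref{p:factor} with $\tau=1/10$ and $\eta=1/(40n^2)$. There are $O(T^{\alpha-c/160})$ exceptional elements. Fix one of the products and a prime $p\in[T^{1/10}/2,T^{1/10}]$. Let $\lambda$ be the density, with respect to the uniform probability measure on $\G(\FF_p)$, of the reduction of a random element of $\Gamma_{H_2}$.

We claim that $\lambda\ll p^{2n-2}$. Given an element of $\Gamma_{H_2}$, permute its rows and columns to write it as $\left(\begin{smallmatrix}M&b\\ b'&d\end{smallmatrix}\right)$, where $|\det M|$ is the largest minor of order $n-1$. By Cramer's rule, $M^{-1}b$ and $b'M^{-1}$ lie in $[-1,1]^{n-1}$. Thus $M$ leaves $O(|\det M|)=O(H_2^{n-1})$ choices for $b$. The last row is then determined modulo the lattice spanned by the other rows, which leaves $O(1)$ choices. A class modulo $p$ contains $O((H_2/p)^{(n-1)^2})$ matrices $M$, and the claim follows. In particular $\|\lambda\|_2\ll p^{n-1}$.

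Next consider the measure on $\Gamma$ given by
$$
\nu(\gamma)=\vol(B_{4X})^{-1}\int_\cO\int_\cO1_{B_{4X}}(x^{-1}\gamma y)\,dx\,dy .
$$
It has bounded mass, and $\nu\gg X^{-\alpha}$ on $\Gamma_X$. Let $\sigma$ be the representation of $\Gamma$ on the functions of mean zero on $\G(\FF_p)$, and let $\pi$ be the induced representation of $\G(\RR)$. Neither has invariant vectors. The vectors $F_u(g)=\sum_\gamma1_\cO(\gamma^{-1}g)\sigma(\gamma)u$ satisfy $\|F_u\|\ll\|u\|$ and $\langle\pi(\beta_{4X})F_u,F_v\rangle=\langle\sigma(\nu)u,v\rangle$. So Theorem \ref{th:gap} gives $\|\sigma(\nu)\|\ll X^{-n/4}$. Since $X\ge T^{3/5}$,
$$
\|\nu*\lambda\|_2\ll1+X^{-n/4}p^{n-1}\ll1 .
$$

For each $\ell\in\Gamma$, the integral points of $\ell^{-1}\Y$ occupy a proportion $O(p^{-c})$ of $\G(\FF_p)$. By the Cauchy--Schwarz inequality, the proportion of $(a,r)\in\Gamma_X\times\Gamma_{H_2}$ with $\ell ar\in\Y$ is $O(p^{-c/2})$. Hence the product contains $O(T^{\alpha(1+\eta)-c/20})=O(T^{\alpha-c/40})$ points of $\Y$.
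\end{proof}

\begin{corollary}\label{c:product}
Let ${\sf Z}\subset\G^s$ have codimension at least $K$ and bounded degree, and let $T_1,\dots,T_s\ge H\ge2$. Then ${\sf Z}$ contains a proportion $O_s(H^{-K/160})$ of $\Gamma_{T_1}\times\cdots\times\Gamma_{T_s}$.
\end{corollary}

\begin{proof}
The points of the first factor over which the fibre of ${\sf Z}$ has codimension $K'$ lie in a subvariety of bounded degree and codimension at least $K-K'$. Apply Theorem \ref{th:crude} and induction on $s$.
\end{proof}

\section{Integral points on nonlinear subvarieties}\label{sec:nonlinear}

In this section and the next we fix $h\ge1$, assume that $n\ge Ch^7$ for a sufficiently large absolute constant $C$, and set
$$
\g=\mathfrak{sl}_n(\CC),\qquad m=n^2,\qquad\theta=10^{-6}h^{-2},\qquad j=\lfloor n^2/(400h^2)\rfloor .
$$

Given polynomials $f_1,\dots,f_h$ on $\M_n$ and a point $y\in\G$, let
$$
E_y=\{x\in\g:\,df_s(y)(yx)=0\hbox{ for all }s\}.
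$$
The set $\U$ of common zeros $y\in\G$ of the $f_s$ at which $E_y$ has codimension $h$ in $\g$ will be called a \emph{patch} of codimension $h$. Every subvariety of bounded degree and codimension at least $h$ is covered by $O(1)$ such patches, defined by polynomials of bounded degree. Indeed, at the smooth points one takes $h$ of the generators of its ideal, and the singular locus is treated by induction on the dimension.

For $y\in\U$, let $\cQ_y$ be the span of the quadratic forms $x\mapsto f''(y)(yx,yx)$ on $E_y$, where $f\in\{\det,f_1,\dots,f_h\}$. The determinant contributes $-\tr(x^2)$. We call $y$ \emph{flat} if $\cQ_y$ is spanned by this form. Theorem \ref{th:nonlinear} will follow from:

\begin{theorem}\label{th:patch}
Let $\U$ be a patch of codimension $h$ defined by polynomials of bounded degree. Then
\begin{enumerate}
\item[(i)] $|\U\cap\Gamma_T|\ll T^{\alpha-h+1/2}$,
\item[(ii)] the number of non-flat points in $\U\cap\Gamma_T$ is $\ll T^{\alpha-h-\theta}$.
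\end{enumerate}
\end{theorem}

The proof has an arithmetic and a geometric ingredient. For the first, let $\mathcal F$ be a finite system of polynomials in $m$ variables, and let $k\ge u\ge1$ be integers with $k+2u\le m$. A common zero $a$ of $\mathcal F$ is \emph{$(k,u)$-curved} if the common kernel of the differentials $df(a)$, $f\in\mathcal F$, has dimension at most $k$, and on every $(k-u)$-dimensional subspace of this kernel the Hessians $f''(a)$ span a space of dimension at least $2u$. Since Grassmannians are complete, this is an open condition on the zero set.

\begin{lemma}\label{l:curved}
If the polynomials in $\mathcal F$ have degree at most $D$, then the number of $(k,u)$-curved integral zeros of norm at most $X$ is $\ll_{m,D}X^{k-u^2/m}$.
\end{lemma}

For the second, call a \emph{jet} a pair $(E,Q)$, where $E\subset\g$ is a subspace of codimension $h$ and $Q$ is a quadratic form on $E$. For $w\in\G$, put $E^w=w^{-1}Ew$ and $Q^w(x)=Q(wxw^{-1})$. Let $\kappa=2h$. A \emph{flag} is a pair of subspaces $B\subset A$ of $\CC^n$ with $\dim B=\operatorname{codim}A=\kappa$. It determines the subspace $\mathfrak n=\Hom(\CC^n/A,B)$ of $\g$, and it is \emph{transverse} to $E$ if $E\cap\mathfrak n$ has codimension $h$ in $\mathfrak n$. We say that the jet is
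\begin{itemize}
\item of \emph{type I}, if $Q$ is non-zero on $E\cap\mathfrak n$ for some transverse flag,
\item of \emph{type II}, if $Q(x)=\tr(\xi x^2)$ on $E$ for some non-scalar matrix $\xi$.
\end{itemize}

\begin{proposition}\label{p:jets}
{\rm (a)} Every jet is of type I or II, unless $Q$ is a multiple of $\tr(x^2)$.

{\rm (b)} Let $(E_i,Q_i)$, $i\le j$, be jets. The tuples $(w_i)\in\G^j$ for which $\bigcap_iE_i^{w_i}$ has codimension less than $(h-\theta)j$ in $\g$ form a set of codimension at least $\theta nj/(20h)$.

{\rm (c)} Suppose that the jets are all of type I or all of type II. Then the same bound holds for the set of tuples $(w_i)$ such that $\bigcap_iE_i^{w_i}$ contains a subspace $S$, of codimension at most $(h+\frac1{20})j$ in $\g$, on which the forms $Q_i^{w_i}$ span a space of dimension less than $j/5$.
\end{proposition}

Lemma \ref{l:curved} is proved at the end of this section, and Proposition \ref{p:jets} in Section \ref{sec:jets}.

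\begin{proof}[Proof of Theorem \ref{th:patch}]
For (i), let $\U'=\U$. For (ii), let $\U'$ be the set of $y\in\U$ such that $\cQ_y$ contains a form of a prescribed type, I or II. By Proposition \ref{p:jets}(a), these two sets cover the non-flat points.

Apply Proposition \ref{p:factor} with $\tau=\theta/(8h)$ and $\eta=\theta/n^2$. There are $O(T^{\alpha-h-1})$ exceptional elements. Fix one of the products, and let $\Phi(a)$ be the proportion of pairs $(\ell,r)\in\Gamma_{H_1}\times\Gamma_{H_2}$ with $\ell ar\in\U'$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
|\U'\cap\Gamma_{H_1}\Gamma_X\Gamma_{H_2}|\ll T^{\alpha+\theta}\Big(\frac1{|\Gamma_X|}\sum_{a\in\Gamma_X}\Phi(a)^j\Big)^{1/j}.
\end{equation}

Here $\Phi(a)^j$ is the proportion of tuples ${\bf b}=(\ell_i,r_i)_{i\le j}$ such that $y_i=\ell_iar_i\in\U'$ for all $i$. For such a tuple, $a$ is a zero of the system $\mathcal F_{\bf b}$ formed by $\det(z)-1$ and the polynomials $f_s(\ell_izr_i)$. Put $w_i=r_i^{-1}$, so that $\ell_i(ax)r_i=y_i(w_ixw_i^{-1})$. If we identify the tangent vector $ax$ with $x$, the common kernel of the differentials of $\mathcal F_{\bf b}$ at $a$ is $\bigcap_iE_{y_i}^{w_i}$. The span of the Hessians on this kernel contains $Q^{w_i}$ for every $Q\in\cQ_{y_i}$. Set
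$$
k=m-1-\lceil(h-\theta)j\rceil,\qquad u=\lfloor j/20\rfloor .
$$
In case (i), call $(a,{\bf b})$ \emph{good} if the kernel has dimension at most $k$. In case (ii), call it good if $a$ is $(k,u)$-curved for $\mathcal F_{\bf b}$.

We count the bad pairs by fixing $a$. The map $(\ell,r)\mapsto(\ell ar,r^{-1})$ is an automorphism of the variety $\G\times\G$. A subspace of $\g$ of dimension $k-u$ has codimension at most $(h+\frac1{20})j$, and $2u<j/5$. So Proposition \ref{p:jets}, applied to each tuple $(y_i)$, shows that the bad ${\bf b}$ lie in a subvariety of $\G^{2j}$ of bounded degree and codimension at least $\theta nj/(20h)$. By Corollary \ref{c:product}, their proportion is
$$
\ll T^{-\tau\theta nj/(3200h)}\le T^{-(h+1)j},
$$
because $n\ge Ch^7$.

We count the good pairs by fixing ${\bf b}$. In case (i), the good $a$ lie on components of dimension at most $k$ of the zero set of $\mathcal F_{\bf b}$, so there are $O(X^{m-(h-\theta)j})$ of them. In case (ii), we have $u^2/m\ge6\theta j$, and Lemma \ref{l:curved} gives $O(X^{m-(h+5\theta)j})$.

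Now $|\Gamma_X|\asymp X^{m-n}$ and $n\le\theta j$. Hence the last factor of \eqref{eq:holder} is $\ll X^{-h+2\theta}+T^{-h-1}$ in case (i), and $\ll X^{-h-4\theta}+T^{-h-1}$ in case (ii). As $X\ge T^{1-\theta/(2h)}$, the right side of \eqref{eq:holder} is $O(T^{\alpha-h+4\theta})$ and $O(T^{\alpha-h-2\theta})$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonlinear}]
Cover $\Y$ by $O(1)$ patches $\U$ of codimension $c$. The non-flat points are estimated by Theorem \ref{th:patch}(ii). The flat points form a closed subset of $\U$. By Lemma \ref{l:flat} below, a component of $\U$ which consists of flat points lies in an affine subspace of codimension $c$, and so meets $\Y$ in a proper subvariety. Thus all the flat points on $\Y$ lie in a subvariety of bounded degree and codimension at least $c+1$. By Theorem \ref{th:patch}(i) with $h=c+1$, this contains $O(T^{\alpha-c-1/2})$ points of $\Gamma_T$.
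\end{proof}

It remains to prove two lemmas. The first is a classical fact of local differential geometry.

\begin{lemma}\label{l:flat}
A component of a patch of codimension $h$ which consists of flat points lies in an affine subspace of $\M_n$ of codimension $h$.
\end{lemma}

\begin{proof}
Let $\phi$ be a local holomorphic parametrisation, and let subscripts of $\phi$ and $\nu$ denote derivatives. The component is cut out transversally in $\M_n$ by $\det-1,f_1,\dots,f_h$. Flatness therefore means that $\phi_{il}\equiv q_{il}\nu$ modulo the tangent space, where $\nu$ is a nowhere tangent vector field and $(q_{il})$ is the matrix of $\tr(x^2)$ on $E_y$. This matrix has rank at least $2$.

Let $\Pi$ be the span of $\nu$ and the tangent space. Differentiating, we get $q_{il}\nu_k\equiv\phi_{ilk}\equiv q_{ik}\nu_l$ modulo $\Pi$. If some $\nu_k$ were not in $\Pi$, these relations would force $(q_{il})$ to have rank at most $1$. So $\Pi$ is constant. It has codimension $h$, and the component lies in a translate of it.
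\end{proof}

\begin{proof}[Proof of Lemma \ref{l:curved}]
Let $\mathcal A$ be the set to be counted. By Cramer's rule, the space of polynomials of degree at most $D$ vanishing on $\mathcal A$ has a basis with integral coefficients of size $X^{O(1)}$. We replace $\mathcal F$ by this basis. The points of $\mathcal A$ remain curved. Let ${\sf V}$ be the new zero set.

Put $P=C_1X^{(k+u)/(k+2u)}$, where $C_1$ is a large constant. At each $a\in\mathcal A$ the Jacobian matrix has a non-zero minor of order $m-k$ and size $X^{O(1)}$, and this has $O(1)$ prime factors in $[P,2P]$. So it suffices to count, for each of $O(1)$ primes $p\in[P,2P]$, the points $a$ at which the Jacobian has rank at least $m-k$ modulo $p$. By B\'ezout's theorem, these fall into $O(p^k)$ classes modulo $p$.

Write the points of one class as $a_0+px$, with $a_0\in\mathcal A$. Reducing the equations modulo $p^2$, we get $df(a_0)x\equiv0\bmod p$ for all $f\in\mathcal F$. Hence the vectors $x$ span at most $k$ dimensions modulo $p$, and every minor of order $k+u$ formed from them is divisible by $p^u$. Such a minor is $\ll(X/p)^{k+u}$, so it vanishes if $C_1$ is large. Therefore the points of the class lie in an affine subspace $\Lambda$ of dimension less than $k+u$.

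Let ${\sf W}$ be a component of ${\sf V}\cap\Lambda$ which meets $\mathcal A$. By openness, ${\sf W}$ has a smooth point $a$ which is curved. For a curve $z(t)$ in ${\sf W}$ with $z(0)=a$, we have
$$
f''(a)(z'(0),z'(0))=-df(a)(z''(0)).
$$
So the restriction of $f''(a)$ to the tangent space of ${\sf W}$ depends only on the restriction of $df(a)$ to the directions in $\Lambda$, and the latter vanishes on the tangent space. The restricted Hessians thus span at most $\dim\Lambda-\dim{\sf W}$ dimensions. If $\dim{\sf W}\ge k-u$, this is less than $2u$, which is impossible at a curved point. Hence $\dim{\sf W}<k-u$, and the class contains $O((X/p)^{k-u})$ points of $\mathcal A$. In total,
$$
|\mathcal A|\ll p^k(X/p)^{k-u}\ll X^{k-u^2/(k+2u)}\le X^{k-u^2/m}.\qedhere
$$
\end{proof}

\section{Curvature of intersections of translates}\label{sec:jets}

We now prove Proposition \ref{p:jets}. The following consequences of the theorem on the dimension of fibres are used repeatedly. Suppose that the coordinates of a tuple are chosen in turn, and that each step \emph{fails} on a constructible set which has codimension at least $K$ whatever the earlier choices were. Then the tuples with at least $s$ failures form a set of codimension at least $sK$. Also, taking a union over a parameter in an $e$-dimensional variety lowers a codimension by at most $e$.

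\begin{lemma}\label{l:segre}
{\rm (i)} If $L\subset\M_N(\CC)$ is an affine subspace, then the set of $(u,v)\in\CC^N\times\CC^N$ with $u\,{}^tv\in L$ has codimension at least $N-\sqrt{\dim L}$.

{\rm (ii)} If $\xi\in\M_n(\CC)$ is not scalar and $L\subset\M_n(\CC)$ is a subspace of dimension at most $4n^2/5$, then $\{g\in\G:\,g\xi g^{-1}\in L\}$ has codimension at least $n/12$.
\end{lemma}

\begin{proof}
(i) On a component of codimension $K<N$, we can choose $N-K$ coordinates of $u$ and $N-K$ coordinates of $v$ which are jointly algebraically independent. Their products $u_iv_l$ satisfy no affine relation, so $\dim L\ge(N-K)^2$.

(ii) After replacing $\xi$ by a conjugate, we may assume that a given component passes through $1$. Choose a basis in which $\xi_{12}\ne0$, and let $g=1+u\,{}^te_1+e_2\,{}^tv$, where $u,v$ lie in the span of $e_3,\dots,e_n$. The lower right block of size $n-2$ of $g\xi g^{-1}$ equals $-\xi_{12}(u-u_0)\,{}^t(v-v_0)$ plus a constant, for suitable fixed $u_0,v_0$. By (i), the component meets this subvariety of $\G$ in codimension at least $n-2-n\sqrt{4/5}\ge n/12$. Since $\G$ is smooth, its codimension in $\G$ is at least as large.
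\end{proof}

For a jet $(E,Q)$, let $E^\perp\subset\M_n(\CC)/\CC$ be the annihilator of $E$ under the trace form. It has dimension $h$.

\begin{proof}[Proof of Proposition \ref{p:jets}(a)]
A flag fails to be transverse exactly when $\xi B\subset A$ for some non-zero $\xi\in E^\perp$. We claim that for a fixed non-scalar $\xi$, this condition has codimension at least $\kappa$. If $\xi B\not\subset B$, it imposes at least $\kappa$ conditions on $A$. Consider now an irreducible family of $\xi$-invariant subspaces $B$. If its members lie in an eigenspace, it has codimension at least $\kappa$. Otherwise a generic vector $e$ in a generic member is not an eigenvector, and the condition $\xi e\in B$ has codimension $n-\kappa\ge\kappa$ among the pairs $e\in B$. This proves the claim. It follows that the non-transverse flags have codimension at least $\kappa-(h-1)=h+1$.

Let $\xi_1,\dots,\xi_h$ represent a basis of $E^\perp$. Consider the scheme of pairs $(U,W)\in\M_{n\times\kappa}\times\M_{\kappa\times n}$ defined by the $\kappa^2+h$ equations
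$$
WU=0,\qquad\tr(\xi_lUW)=0\quad(l\le h).
$$
The equations have independent differentials at the points where $U$ and $W$ have rank $\kappa$ and the flag $(\operatorname{im}U,\ker W)$ is transverse. The remaining points have codimension greater than $\kappa^2+h$, by the previous paragraph and because $n-\kappa+1>\kappa^2+h$. So the former points are dense, and the scheme is a generically reduced complete intersection. Hence it is reduced.

Extend $Q$ to $\M_n$, and suppose that the jet is not of type I. Then $Q(UW)$ vanishes on the scheme, and therefore lies in its ideal:
$$
Q(UW)=\sum_l\lambda_l(U,W)\tr(\xi_lUW)+\tr(M(U,W)WU),
$$
where the functions $\lambda_l$ and the $(\kappa\times\kappa)$-matrix $M$ are bilinear. Average this identity over the unitary group, acting by $(U,W)\mapsto(Ug^{-1},gW)$. By Schur's lemma, we may then assume that each $\lambda_l$ is a linear function of $x=UW$, and that $M=W\xi U+\lambda(x)\cdot1$ for a matrix $\xi$ and a linear form $\lambda$. Thus
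$$
Q(x)=\sum_l\lambda_l(x)\tr(\xi_lx)+\tr(\xi x^2)+\lambda(x)\tr x
$$
for all $x$ of rank at most $\kappa$. Since $\kappa\ge2$ and both sides are quadratic forms, this holds for all $x$. On $E$ it reads $Q(x)=\tr(\xi x^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:jets}(b)]
Say that step $i$ fails if $w_i^{-1}E_i^\perp w_i$ has non-zero intersection with the sum of the earlier such spaces. By Lemma \ref{l:segre}(ii) and a union over $E_i^\perp$, this has codimension at least $n/12-h\ge n/20$. The tuples in question have more than $\theta j/h$ failures.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:jets}(c) for type I]
We degenerate the forms $Q_i$ to forms of bounded rank. Extend each $Q_i$ to $\g$, and put $t=\lfloor(h+\frac1{20})j\rfloor$. We may require $S$ to have codimension exactly $t$, so the set of tuples in question is closed. Take a component, of codimension $K$. After conjugating the jets, we may assume that it contains $(1,\dots,1)$.

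The condition on the flag in the definition of type I is open, so one flag $B\subset A$ serves for all the jets. Write $\CC^n=V_1\oplus V_0\oplus V_2$, with $V_2=B$ and $V_0\oplus V_2=A$. Then $\mathfrak n=\Hom(V_1,V_2)$. For $u\in\Hom(V_1,V_0)$ and $v\in\Hom(V_0,V_2)$, the element $w=1-u+v$ of $\G$ satisfies
\begin{equation}\label{eq:conj}
wxw^{-1}=(1+v)x(1+u)\qquad\hbox{for }x\in\mathfrak{sl}(V_0).
\end{equation}
Intersecting our component with the affine space of all tuples $(u_i,v_i)_{i\le j}$, we get a subvariety ${\sf Z}$ of that space of codimension at most $K$. Its asymptotic cone ${\sf Z}_\infty$, which consists of the limits of $s^{-1}z$ with $z\in{\sf Z}$ and $s\to\infty$, has the same dimension.

Fix $(u_i,v_i)\in{\sf Z}_\infty$, and define $\pi_i:\mathfrak{sl}(V_0)\to\mathfrak n$ by $\pi_i(x)=v_ixu_i$. Along a sequence defining this point, the maps \eqref{eq:conj} divided by $s^2$ converge to the $\pi_i$. Intersect the corresponding subspaces $S$ with $\mathfrak{sl}(V_0)$, shrink them to codimension $t$ there, and pass to a limit in the Grassmannian. We obtain $S_\infty\subset\mathfrak{sl}(V_0)$ of codimension $t$ such that $\pi_i(S_\infty)\subset E_i\cap\mathfrak n$ for all $i$, and the forms $Q_i\circ\pi_i$ span fewer than $j/5$ dimensions on $S_\infty$.

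Say that step $i$ fails if $\pi_i$ does not map $\bigcap_{l<i}\ker\pi_l$ onto $\mathfrak n$. We claim that there are at least $j/(20h)$ failures. Suppose not, and let $I$ be the set of the other indices. The map $(\pi_i)_{i\in I}$ is onto $\mathfrak n^I$. So the image of $S_\infty$ has codimension at most $t-h|I|\le j/10$ in $\bigoplus_{i\in I}(E_i\cap\mathfrak n)$. A form $\sum_{i\in I}c_iQ_i$ on this direct sum which vanishes on the image has rank at most $j/5$. Each $Q_i$ is non-zero on its own summand, so at most $j/5$ of the $c_i$ are non-zero. A linear space of such vectors $(c_i)$ has dimension at most $j/5$. Hence the forms $Q_i\circ\pi_i$ span at least $|I|-j/5>j/5$ dimensions on $S_\infty$, a contradiction.

If step $i$ fails, then $u_iDv_i\in L$ for some non-zero $D\in\Hom(V_2,V_1)$, where
$$
L=\CC\cdot1+\sum_{l<i}u_l\Hom(V_2,V_1)v_l,\qquad\dim L\le\kappa^2j+1\le n^2/100+1 .
$$
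For fixed $D$ and in suitable bases, $u_iDv_i$ is a non-empty sum of products of a column of $u_i$ and a row of $v_i$, each column and row occurring at most once. Fix all the variables except one such column and row, and apply Lemma \ref{l:segre}(i). After a union over $D$, we see that failure has codimension at least $n-2\kappa-(n/10+1)-\kappa^2\ge n/2$. Therefore $K\ge nj/(40h)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:jets}(c) for type II]
Write $Q_i(x)=\tr(\xi_ix^2)$, so that $Q_i^{w_i}$ corresponds to $w_i^{-1}\xi_iw_i$. Given $S$, let $\Xi$ be the space of matrices $\xi$ such that $\tr(\xi x^2)$ vanishes on $S$.

Every $\xi\in\Xi$ has rank less than $n/2$. Indeed, the radical of the form $\tr(\xi x^2)$ on $\M_n$ is $\{x:\,\xi x=-x\xi\}$. Let $n_\lambda$ be the multiplicity of $\lambda$ in the characteristic polynomial of $\xi$. If $\dim\ker\xi\le n/2$, then the Jordan form shows that the radical has dimension at most
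$$
\sum_{\lambda\ne0}n_\lambda n_{-\lambda}+n_0\dim\ker\xi\le\frac{(n-n_0)^2+n_0n}2\le\frac{n^2}2 .
$$
The form then cannot vanish on $S$, whose codimension in $\M_n$ is less than $n^2/4$.

Let $\xi_*\in\Xi$ have maximal rank. Every $\xi\in\Xi$ maps $\ker\xi_*$ into $\operatorname{im}\xi_*$, since otherwise $\xi_*+\epsilon\xi$ would have larger rank for small $\epsilon$. (This observation is due to Flanders \cite{Fl}.) So $\Xi$ lies in a space $L_0$ of dimension less than $3n^2/4$, determined by the pair $(\ker\xi_*,\operatorname{im}\xi_*)$. Such pairs depend on at most $n^2/2$ parameters.

For fixed $L_0$, say that step $i$ fails if $w_i^{-1}\xi_iw_i$ lies in the span of $L_0$ and the earlier conjugates. By Lemma \ref{l:segre}(ii), this has codimension at least $n/12$. Each tuple in question has at least $4j/5$ failures for some $L_0$. So these tuples have codimension at least $nj/15-n^2/2\ge nj/30$.
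\end{proof}

\section{Integral points on linear sections}

Theorem \ref{th:main} follows by applying to each component of $\Y$ either Theorem \ref{th:nonlinear} or the next result. (A component of codimension greater than $c$ is covered by Theorem \ref{th:patch}(i) with $h=c+1$.)

\begin{theorem}\label{th:linear}
If $n\ge Cc^2$, then every affine subspace of $\M_n$ of codimension $c$ contains $O_n(T^{\alpha-c})$ points of $\Gamma_T$.
\end{theorem}

We shall fix $n-2$ rows and parametrise the other two by $\SL_2(\ZZ)$. This requires a version of Theorem \ref{th:SSV} for columns $g_1,g_2$ of unequal sizes, and an estimate for short vectors orthogonal to random rows. Both are proved after the theorem.

\begin{lemma}\label{l:sl2}
Let $1\le X_1\le X_2$. There is a finitely supported function $W\ge0$ on $\SL_2(\ZZ)$, of total mass $O(X_1X_2)$, such that $W(g)\ge1$ whenever $|g_l|_\infty\le X_l$ for $l=1,2$, and the following holds. If $\xi_1,\xi_2\in\RR^2$ and $1\le Q\le X_1^{1/5}$, then
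$$
\sum_gW(g)\,e(\xi_1\cdot g_1+\xi_2\cdot g_2)\ll X_1X_2Q^{-1/3},
$$
unless there is $q\le Q$ with $\langle q\xi_l\rangle\le Q^5/X_l$ for $l=1,2$.
\end{lemma}

\begin{lemma}\label{l:short}
Let $r$ be a uniformly random point of $\ZZ^n\cap[-T,T]^n$. For $1\le s<n$ and $1\le V\le T^{n-s}$,
$$
\sum_{v\in\ZZ^n,\ 0<|v|\le V}\mathbb P(r\cdot v=0)^{n-s}\ll V^{s+1}T^{s-n}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:linear}]
We may assume that the subspace is defined by $c$ independent rational equations. After permuting the rows and changing a sign, it suffices to count the matrices in which the first $n-2$ rows span a lattice of the largest covolume among all sets of $n-2$ rows. Let $A$ be the matrix formed by these rows $r_1,\dots,r_{n-2}$, let $\Delta\le T^{n-2}$ be the covolume, and let $x_1,x_2$ be the last two rows.

By row reduction, we may assume that $c'$ of the equations have independent parts in $(x_1,x_2)$, and that the other $c-c'$ involve only $A$. The latter determine $c-c'$ entries of $A$ in terms of the rest, and we select $n-2-c$ \emph{free rows} containing none of these entries. The number of matrices $A$ which satisfy these equations, together with a condition on the free rows, is
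\begin{equation}\label{eq:free}
\ll T^{n(n-2)-(c-c')}\cdot\mathbb P(\hbox{condition}),
\end{equation}
where the probability refers to independent random rows as in Lemma \ref{l:short}.

\emph{The sum over the last two rows.} Fix a matrix $A$ which occurs. Its rows span a primitive lattice. Let $P$ be the orthogonal projection onto $\ker A$, and write $x=\vartheta(x)A+Px$ for $x\in\RR^n$. The maximality of $\Delta$ gives $\vartheta(x_1),\vartheta(x_2)\in[-1,1]^{n-2}$.

Choose a reduced basis $y_1,y_2$ of $\ZZ^n\cap\ker A$, so that $|y_1|\le|y_2|$ and $|y_1||y_2|\asymp\Delta$. The map $x\mapsto(x\cdot y_1,x\cdot y_2)$ identifies the quotient of $\ZZ^n$ by the row lattice with $\ZZ^2$. For a suitable sign of $y_2$, the determinant condition says that $g=(x_s\cdot y_l)_{s,l}$ lies in $\SL_2(\ZZ)$. The columns of $g$ satisfy $|g_l|_\infty\le X_l:=T|y_l|$, and $X_1X_2\asymp T^2\Delta$.

Let $W$ be given by Lemma \ref{l:sl2}. Fix a Schwartz function $\phi\ge0$ on $\RR^{n-2}$ with $\phi\ge1$ on $[-1,1]^{n-2}$ and $\hat\phi$ supported in $[-\frac12,\frac12]^{n-2}$. For $\omega=(\omega_1,\omega_2)\in(\RR/\ZZ)^{2n}$, set
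$$
S_A(\omega)=\sum_{x_1,x_2:\ \det g=1}\phi(\vartheta(x_1))\phi(\vartheta(x_2))W(g)\,e(\omega_1\cdot x_1+\omega_2\cdot x_2).
$$
The $(x_1,x_2)$-parts of the first $c'$ equations span a $c'$-dimensional subtorus $\TT$ of $(\RR/\ZZ)^{2n}$, which does not depend on $A$. By orthogonality, the number of points with the given $A$ is at most $\int_\TT|S_A(\omega)|\,d\omega$.

Since $A\ZZ^n=\ZZ^{n-2}$, we can choose lifts $\tilde\omega_s\in\RR^n$ with $|A\tilde\omega_s|_\infty\le1/2$. Poisson summation over the row lattice leaves a single term:
$$
S_A(\omega)=\hat\phi(-A\tilde\omega_1)\hat\phi(-A\tilde\omega_2)\sum_gW(g)\,e(\xi_1\cdot g_1+\xi_2\cdot g_2),
$$
where $P\tilde\omega_s=\xi_{1,s}y_1+\xi_{2,s}y_2$. In particular $|S_A|\ll T^2\Delta\le T^n$. Together with \eqref{eq:free}, this settles the case $c'=0$.

Let $c'\ge1$, and choose $c'$ coordinates onto which $\TT$ projects surjectively. Let $R=R(\omega)$ be the maximum, over these coordinates $\beta$ of $\omega$, of $\min_{q\ge1}(q+T\langle q\beta\rangle)$. Then $1\le R\le T+1$, and the set $\{R\le R_0\}$ has measure $O((R_0^2/T)^{c'})$ in $\TT$. Summing over dyadic ranges, we get $\int_\TT R^{-2c-1}d\omega\ll T^{-c'}$. So it suffices to prove that
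\begin{equation}\label{eq:goal}
\sum_A|S_A(\omega)|\ll T^{\alpha-(c-c')}R^{-2c-1}.
\end{equation}

\emph{The exceptional matrices $A$.} Fix $\omega$, and put $Q=R^{6c+3}$. Let $\psi\in\RR^n$ be a fixed lift of that $\omega_s$ which contains a coordinate $\beta$ attaining the maximum $R$. We claim that $|S_A(\omega)|\ll T^nQ^{-1/3}=T^nR^{-2c-1}$, unless one of the following holds.
\begin{enumerate}
\item[(E1)] The rows $r_i$ are orthogonal to a non-zero integral vector of length at most $Q^5$.
\item[(E2)] There are $q\le Q$ and $\chi\in q^{-1}\ZZ^n$ with $|\psi-\chi|\ll Q^5/T$ such that, for every $i$,
\begin{equation}\label{eq:chi}
r_i\cdot\chi\in\ZZ\qquad\hbox{and}\qquad|r_i\cdot(\psi-\chi)|\le1/2 .
\end{equation}
\end{enumerate}
If $\Delta<T^{n-2}/Q$, the bound $|S_A|\ll T^2\Delta$ proves the claim. Otherwise the least singular value of $A$ is at least $T/Q$, so that $|\tilde\omega_s-P\tilde\omega_s|\ll Q/T$. If (E1) fails, then $X_1\ge Q^5$ and Lemma \ref{l:sl2} applies. In its exceptional case, $P\tilde\omega_s$ is within $O(Q^5/T)$ of a point of $q^{-1}(\ZZ y_1+\ZZ y_2)$. Translating this point by the integral vector $\psi-\tilde\omega_s$ gives (E2). This proves the claim.

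In view of \eqref{eq:free}, the bound \eqref{eq:goal} follows once we show that (E1) and (E2), imposed on the free rows only, have probability $O(R^{-2c-1})$. Note that $Q\le(2T)^{6c+3}$ and $n\ge Cc^2$. By Lemma \ref{l:short}, the probability of (E1) is $\ll Q^{5(c+3)}T^{c+2-n}\ll T^{-2c-1}$.

For (E2), let $p(\chi)$ be the probability that one row satisfies \eqref{eq:chi}. Let $q'$ be the denominator of the coordinate of $\chi$ in the position of $\beta$, and let $z$ be the same coordinate of $\psi-\chi$. Then $R\le q'(1+T|z|)$. Varying only this coordinate of the row, we obtain
$$
p(\chi)\ll\frac1T+\min\left(\frac1{q'},\frac1{1+T|z|}\right)\ll R^{-1/2}.
$$

Put $s=17c+10$ and fix $q$. The sum $\sum_\chi p(\chi)^{n-s}$ is the expected number of $\chi$ which satisfy \eqref{eq:chi} for $n-s$ random rows. Given the rows, each $r_i\cdot\chi$ takes at most two values. Two points $\chi$ with the same values differ by $v/q$, where $v\in\ZZ^n$ is orthogonal to the rows and $|v|\ll Q^6$. So Lemma \ref{l:short} gives
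$$
\sum_\chi p(\chi)^{n-s}\ll1+Q^{6(s+1)}T^{s-n}\ll1 .
$$
Hence the probability of (E2) is at most
$$
\sum_{q\le Q}\sum_\chi p(\chi)^{n-2-c}\ll QR^{-(s-2-c)/2}=R^{-2c-1}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sl2}]
Fix a non-negative $w\in C_c^\infty(\RR^4)$ with $w\ge1$ on $[-2,2]^4$. For each $Y=2^{-i}X_1\ge1$, $i\ge0$, put $J=4X_2/Y$ and
$$
W_Y(g)=\sum_{|t|\le J}w\big((g_1,g_2-tg_1)/Y\big),
$$
where $t$ runs over integers. Let $W=\sum_YW_Y$. The component of $g_2$ orthogonal to $g_1$ has length at most $1$. It follows that $W_Y(g)\ge1$ if $Y/2<|g_1|_\infty\le Y$ and $|g_2|_\infty\le X_2$. The mass of $W_Y$ is $O(JY^2)=O(YX_2)$. So we may assume that $Q$ is large, and discard the terms with $Y<X_1/Q$.

Let $Y\ge X_1/Q$, and put $\epsilon=Q^2/Y\le Q^{-2}$. After the substitution $g_2\mapsto g_2+tg_1$, the term $t$ contributes the sum of Theorem \ref{th:SSV} at the frequency $(\xi_1+t\xi_2,\xi_2)$. This is always $O(Y^2)$. It is $O(Y^2Q^{-1/3})$ unless some $q\le Q$ satisfies
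\begin{equation}\label{eq:t}
\langle q(\xi_1+t\xi_2)\rangle\le\epsilon\qquad\hbox{and}\qquad\langle q\xi_2\rangle\le\epsilon .
\end{equation}
If, for every $Y$, this happens for at most $JQ^{-1/3}$ values of $t$, then summing over $Y$ gives the required bound.

Otherwise, for some $Y$, a single $q$ satisfies \eqref{eq:t} for at least $JQ^{-4/3}$ values of $t$. Let $\zeta\in[-\epsilon,\epsilon]$ be a coordinate of $q\xi_2$ reduced modulo $1$. If $\zeta\ne0$, the first inequality in \eqref{eq:t} has $O(\epsilon J+\epsilon/|\zeta|)$ solutions $t$. As $\epsilon\le Q^{-2}$, we conclude that $\langle q\xi_2\rangle\ll Q^{4/3}\epsilon/J\ll Q^{10/3}/X_2$. Then $\langle q\xi_1\rangle\le\epsilon+J\langle q\xi_2\rangle\ll Q^{13/3}/X_1$. For large $Q$, this is the exceptional case of the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:short}]
Let $\Lambda_v\subset\ZZ^n$ be the primitive lattice whose span is that of the integral points of $[-T,T]^n$ orthogonal to $v$. Let $u\ge1$ be its corank and $D$ its covolume. Minkowski's second theorem gives $\mathbb P(r\cdot v=0)\ll(T^uD)^{-1}$. It also gives $D\ll|v|$, because $\Lambda_v$ is spanned over $\mathbb Q$ by the first $n-u$ successive minima of $\ZZ^n\cap v^\perp$.

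The vector $v$ lies in the orthogonal lattice of $\Lambda_v$, which is primitive, of rank $u$ and of covolume $D$. There are $O(D^n)$ primitive lattices of covolume at most $D$ by Schmidt's theorem \cite{Sch}, and one of rank $u$ contains $O(V^u)$ vectors of length at most $V$. So the sum is
$$
\ll\sum_{u=1}^n\ \sum_{D=2^i\ll V}D^nV^u(T^uD)^{s-n}\ll V^s\sum_{u=1}^n(VT^{s-n})^u\ll V^{s+1}T^{s-n}.\qedhere
$$
\end{proof}

\end{document}
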